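\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=28mm]{geometry}
\usepackage{booktabs}
\usepackage[hidelinks]{hyperref}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\Hom}{Hom}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\title[$q$-Steiner systems in bounded dimension]{$q$-Steiner systems in bounded dimension\\via auxiliary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
A $q$-Steiner system $S_q(2,k,n)$ is a family of $k$-dimensional
subspaces of $\Fq^n$ covering every $2$-dimensional subspace exactly
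once. Keevash, Sah and Sawhney proved that such systems exist when $n$
is admissible and large in terms of both $k$ and $q$. We remove the
dependence on $q$. For every $k\ge3$ there is $n_0(k)$ such that, for
every prime power $q$ and every $n\ge n_0(k)$, an $S_q(2,k,n)$ exists if
and only if $n\equiv1$ or $k\pmod{k(k-1)}$. In particular, there is a
single dimension in which $q$-Steiner triple systems exist over all
finite fields. The proof combines an algebraic approximate
decomposition, a switching argument on the orbits of an auxiliary
field, and absorbers of bounded dimension. It also gives an embedding
theorem for partial systems and optimal constant-dimension codes, both
uniformly in $q$.
\end{abstract}
\maketitle

\section{Introduction}

A $q$-Steiner system $S_q(t,k,n)$ is a family of $k$-dimensional
subspaces of $\Fq^n$ such that each $t$-dimensional subspace lies in
exactly one member. For $t=1$ these are spreads. The existence problem
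for $2\le t<k<n$ goes back to Cameron \cite{Cam} and Delsarte
\cite{Del76}, and Metsch \cite{Met} conjectured that there are no
examples. The problem gained further interest from network coding,
where such systems are optimal constant-dimension codes \cite{KK,EV}.

Designs that cover each $t$-subspace more than once were constructed
by Thomas \cite{Tho} and Suzuki \cite{Suz}, and for every $t$ by Fazeli,
Lovett and Vardy \cite{FLV}. The first Steiner system, an
$S_2(2,3,13)$, was found by computer by Braun, Etzion,
\"Osterg{\aa}rd, Vardy and Wassermann \cite{BEOVW}. Keevash, Sah and
Sawhney \cite{KSS} then proved that, for fixed $q,t,k$, the divisibility
conditions are sufficient for all large $n$.

This leaves open whether a given triple $(t,k,n)$ can work for every
field. Spreads have this property, as do Suzuki's designs, and the
$q$-analogue of the Fano plane is the best-known instance of the
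question. We know of no triple with $2\le t<k<n$ for which existence
had been proved for infinitely many $q$. The semi-random method behind
\cite{KSS}, and behind the asymptotic packings of Blackburn and Etzion
\cite{BE}, treats the number of $t$-subspaces in a block as fixed while
the degrees grow. When $n$ is fixed, both quantities are polynomial in
$q$, and that method does not apply.

Giannoni \cite{Gia}, extending work of Giannoni and Neri, recently
constructed extremal evasive subspaces by making them linear over an
auxiliary field. Bad relations then fall into scalar orbits, so that
many rank conditions can be met at once. Direct sums carry the result
to all large admissible dimensions, with a threshold that does not
involve $q$.

We transfer this idea to designs with $t=2$. An auxiliary field first
gives simultaneous solutions of the rank conditions arising in an
algebraic approximate design. To repair that design, we use only
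families of blocks that are invariant under translation by the
multiplication maps of an auxiliary field. Lines then fall into orbits,
and the degree conditions at all points reduce to a count of orbits.
The theorems of \cite{Gia} and \cite{KSS} are not used, and the proof
is self-contained.

\subsection{Main results}
Call a positive integer $n$ \emph{admissible} if $n\equiv1$ or
$k\pmod{k(k-1)}$.

\begin{theorem}\label{thm:main}
For every $k\ge3$ there is an integer $n_0(k)$ with the following
property. For every prime power $q$ and every $n\ge n_0(k)$, an
$S_q(2,k,n)$ exists if and only if $n$ is admissible.
\end{theorem}

Thus the question above has a positive answer for $t=2$ and every $k$.
The table compares this with the earlier results for $t=2$. The index
is the number of blocks through each $2$-subspace.

\begin{center}\small
\begin{tabular}{@{}llll@{}}
\toprule
Index & Range & Fields & Source\\
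\midrule
$q^2+q+1$ & $k=3$, $n\ge7$, $\gcd(n,6)=1$ & every $q$ & \cite{Tho,Suz}\\
$1$ & $k=3$, $n=13$ & $q=2$ & \cite{BEOVW}\\
$1$ & admissible $n\ge n_0(k,q)$ & $q$ fixed in advance & \cite{KSS}\\
$1$ & admissible $n\ge n_0(k)$ & every $q$ & Theorem~\ref{thm:main}\\
\bottomrule
\end{tabular}
\end{center}

The system can be required to contain prescribed blocks.

\begin{theorem}\label{thm:embed}
For all $k\ge3$ and $t_0\ge1$ there is an integer $n_0(k,t_0)$ with the
following property. Let $q$ be a prime power, and let $\mathcal A$ be a
family of $k$-subspaces of $\Fq^{t_0}$, any two meeting in dimension at
most one. Then $\mathcal A$ extends to an $S_q(2,k,n)$ for every
admissible $n\ge n_0(k,t_0)$.
\end{theorem}

Let $A_q(n,d;k)$ be the largest size of a code of $k$-subspaces of
$\Fq^n$ with minimum subspace distance $d$. Theorem~\ref{thm:main} shows
that the packing bound is attained: for every $q$ and every admissible
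$n\ge n_0(k)$,
\[
 A_q(n,2k-2;k)=\frac{(q^n-1)(q^{n-1}-1)}{(q^k-1)(q^{k-1}-1)}.
\]

Our thresholds are computable but very large. We obtain nothing about
small cases such as $S_q(2,3,7)$, and we do not treat $t\ge3$.

\subsection{Structure of the argument}
The central step is Theorem~\ref{thm:lift}: a dense set of lines that
satisfies the divisibility conditions can be decomposed into blocks
after a blow-up of bounded dimension. Blow-ups by vector spaces go back
to Wilson \cite{Wil}. Section~\ref{sec:signed} treats signed
decompositions and absorbers. Its splitting and elimination procedure
is the one of Keevash \cite{Kee}, also used in \cite{KSS}, and we
arrange it to fit in bounded dimension. Section~\ref{sec:approx} gives
the approximate decomposition, and Section~\ref{sec:lift} makes it
exact. Section~\ref{sec:holes} covers the lines that a blow-up misses
and proves Theorems~\ref{thm:main} and~\ref{thm:embed}.

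\section{Geometric and combinatorial preliminaries}

Fix $k\ge3$, and let $q$ be a power of the prime $p$. A \emph{constant}
is an integer that does not depend on $q$; all constants may depend on
$k$. \emph{Points}, \emph{lines} and \emph{blocks} are subspaces of
dimension $1$, $2$ and $k$. Two subspaces are \emph{skew} if they meet
in zero. Put $[j]=(q^j-1)/(q-1)$. A $j$-space contains at most
$q^{2j-2}$ lines, and a block contains exactly
\[
 b=[k][k-1]/[2].
\]
We repeatedly use that a vector space over a field of order $Q$ is not
a union of $Q$ or fewer proper subspaces.

\subsection{Divisibility and blow-ups}
A \emph{graph} is a set of lines, identified with its indicator
function. The set of lines of $U$ is $\cL(U)$. A \emph{partial design}
is a family $\cT$ of blocks no two of which share a line, and
$\cL(\cT)$ is the set of lines in its blocks. A graph of this form is
\emph{decomposable}. If $\cL(\cT)\subseteq Y$, then $\cT$ is a partial
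design \emph{in} $Y$, with \emph{leftover} $Y\setminus\cL(\cT)$.

For an integer function $f$ on lines, let $|f|$ be the sum of its
values, and let its \emph{degree} at a point be the sum over the lines
through that point. We call $f$ \emph{divisible} if $b$ divides $|f|$
and $[k-1]$ divides every degree. Decomposable graphs are divisible,
and so are differences of divisible functions.

\begin{lemma}\label{lem:adm}
The graph $\cL(\Fq^n)$ is divisible if and only if $n$ is admissible.
\end{lemma}
\begin{proof}
The two conditions are $[k-1]\mid[n-1]$ and $[k][k-1]\mid[n][n-1]$.
They hold for admissible $n$, because $[k]$ and $[k-1]$ are coprime.
Conversely, the first gives $(k-1)\mid(n-1)$. The second shows that
$q^k-1$ divides $(q^i-1)(q^j-1)$, where $i=\gcd(k,n)$ and
$j=\gcd(k,n-1)$. This is impossible if $i,j\le k/2$. Hence $k$ divides
$n$ or $n-1$.
\end{proof}

For $U\le V$ and a linear map $\varphi:U\to W$, the \emph{lift} of $U$
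by $\varphi$ is $\{x+\varphi(x):x\in U\}\le V\oplus W$. The
\emph{blow-up} $Y[W]$ of a graph $Y$ is the set of all lifts of its
lines. We have $Y[W][W']=Y[W\oplus W']$. A blow-up multiplies the
degrees by $|W|$ and the size by $|W|^2$, so $Y$ is divisible if and
only if $Y[W]$ is.

The next lemma is the lifted Gabidulin code \cite{Del78,Gab,KK}.

\begin{lemma}\label{lem:gab}
Let $W$ be an extension field of $\Fq$, and let $\iota:U\to W$ be linear
and injective. Every linear map from a line of $U$ to $W$ is the
restriction of exactly one map $\alpha\iota+\beta\iota^q$ with
$\alpha,\beta\in W$. Hence, for any fixed $\varphi:U\to W$, the lifts of
$U$ by the maps $\varphi+\alpha\iota+\beta\iota^q$ cover each line of
$\cL(U)[W]$ exactly once.
\end{lemma}
\begin{proof}
For independent $x,y$, the determinant
$\iota(x)\iota(y)^q-\iota(y)\iota(x)^q$ is nonzero, since
$\iota(x)/\iota(y)\notin\Fq$.
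\end{proof}

In particular, if $\cT$ is a partial design and $\dim W\ge k$, then
$\cL(\cT)[W]$ has a decomposition containing $\cT$.

\subsection{Dense and sparse graphs}
Let $K<V$, and consider graphs whose lines are skew to $K$. Let $y$ be
a uniformly random vector of $V$. A graph $Y$ is \emph{$\eta$-dense
outside $K$} if $\Pr(\langle x,y\rangle\notin Y)\le\eta$ for every
$x\notin K$. A graph $S$ is \emph{$\rho$-sparse outside $K$} if
$\Pr(\langle x,y\rangle\in S)\le\rho$ for every $x\notin K$. We omit
$K$ when it is zero. Both properties pass to blow-ups, with $K$
replaced by $K\oplus W$. Density forces $q^{1-\dim(V/K)}\le\eta$. A
subspace is \emph{$Y$-complete} if it is skew to $K$ and all its lines
belong to $Y$.

\begin{lemma}\label{lem:ext}
Let $Y$ be $\eta$-dense and $S$ be $\rho$-sparse outside $K$. Let
$T\ne0$ be $Y$-complete, and let $\dim T\le j<\dim V$.
\begin{enumerate}
\item With probability at least $1-q^{2\dim T}\eta$, the space
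$T+\langle y\rangle$ is $Y$-complete and larger than $T$.
\item Among the $j$-spaces containing $T$, the proportion that are not
$Y$-complete is at most $q^{2j}\eta$.
\item Among the same spaces, the proportion that are skew to $K$ and
contain a line of $S\setminus\cL(T)$ is at most $q^{2j}\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
The new lines of $T+\langle y\rangle$ are $\langle x,y+t\rangle$ with
$x,t\in T$ and $x\ne0$, and $y+t$ is uniform. A union bound proves (1).
For (2) and (3), add $j-\dim T$ random vectors one at a time and apply
the same bound at each step, stopping if the span meets $K$. The total
is at most $q^{2j-1}\eta$ or $q^{2j-1}\rho$, respectively. The span has
dimension $j$ with probability at least $1/2$, and it is then uniform.
\end{proof}

\section{Signed decompositions and absorbers}\label{sec:signed}

Let $\Lambda(Y)$ be the group of integer functions generated by the
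graphs $\cL(B)$, where $B$ runs over the $Y$-complete blocks. Signed
subspace designs were studied by Ray-Chaudhuri and Singhi \cite{RS}.
We need versions of their results inside dense graphs, with
coefficients bounded by a constant power of $q$.

\begin{lemma}\label{lem:decode}
There are a constant $C$ and a positive integer $D\le q^C$ such that,
for every line $\ell$ of a $(k+2)$-space $U$,
\begin{equation}\label{eq:decode}
 D\,\ell=\sum_{B\le U}c_B\,\cL(B),\qquad c_B\in\mathbb Z,\quad |c_B|\le q^C.
\end{equation}
Suppose that each line of a graph $Y$ in $V$ lies in a $Y$-complete
$(k+2)$-space. Then every $f\in\Lambda(Y)$ with values bounded by $q^c$
has a representation with coefficients bounded by $q^{c'}$, where $c'$
depends only on $c$ and $\dim V$.
\end{lemma}
\begin{proof}
For a point $x$, let $S_x$ be the set of lines of $U$ through $x$.
Each line skew to $\ell$ lies in $q^{2k-4}$ blocks skew to $\ell$, so
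\begin{equation}\label{eq:skew}
 \sum_{B\cap\ell=0}\cL(B)
 =q^{2k-4}\Bigl(\cL(U)-\sum_{x\le\ell}S_x+q\,\ell\Bigr).
\end{equation}
Let $a>a'$ be the numbers of blocks of $U$ through a line and through a
$3$-space. Then $\sum_B\cL(B)=a\cL(U)$ and
$\sum_{B\ge x}\cL(B)=(a-a')S_x+a'\cL(U)$. Eliminating $\cL(U)$ and the
$S_x$ gives \eqref{eq:decode} with $D=a(a-a')q^{2k-3}$.

For the second assertion, reduce the coefficients of any representation
of $f$ modulo $D$. The error is $D$ times an integer function bounded
by a constant power of $q$. Apply \eqref{eq:decode} to each of its lines.
\end{proof}

\begin{lemma}\label{lem:lattice}
Let $Y$ be $q^{-2k-5}$-dense outside $K$, and let $f$ be a divisible
function supported on $Y$. Then $q^Cf\in\Lambda(Y)$.
\end{lemma}
\begin{proof}
Let $g(\ell)$ be the image of $\ell$ in
$(\mathbb Z^Y/\Lambda(Y))\otimes\mathbb Z[1/p]$. We show that
$\sum f(\ell)g(\ell)=0$. This suffices: it gives $p^jf\in\Lambda(Y)$ for
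some $j$, we have $Df\in\Lambda(Y)$ by \eqref{eq:decode}, and
$\gcd(p^j,D)$ divides $q^C$.

Write \emph{complete} for $Y$-complete. All the extensions chosen below
exist by Lemma~\ref{lem:ext}(1). On a complete $(k+2)$-space $U$,
identity \eqref{eq:skew} gives an element $c_U$ and a function $h_U$ on
points with
\[
 g(\ell)=c_U+\sum_{x\le\ell}h_U(x)\qquad(\ell\le U).
\]
For points $x,y$ of a complete $3$-space $\Pi$, put
\[
 \delta_\Pi(x,y)=\frac1q\Bigl(\sum_{x\le\ell\le\Pi}g(\ell)
                  -\sum_{y\le\ell\le\Pi}g(\ell)\Bigr).
\]
This equals $h_U(x)-h_U(y)$ for every complete $(k+2)$-space $U\ge\Pi$.
Given two complete $3$-spaces $\Pi,\Pi'$ through $\ell=x+y$, choose $v$
that extends both to complete $4$-spaces. Comparison with
$\ell+\langle v\rangle$ shows that $\delta_\Pi(x,y)=\delta_{\Pi'}(x,y)$.
Denote this value by $\delta(x,y)$.

Call two points adjacent if they span a line of $Y$. For a closed walk
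of length at most five, there is a point that extends each of its edges
to a complete $3$-space. Hence $\delta$ sums to zero along the walk. Any
two points outside $K$ have a common neighbour, so
$\delta(x,y)=h(x)-h(y)$ for a single function $h$.

It follows that $g(\ell)-\sum_{x\le\ell}h(x)$ is constant on each
complete $(k+2)$-space. For any two lines of $Y$, there is a third that
spans a complete $4$-space with each of them. Thus
$g(\ell)=c+\sum_{x\le\ell}h(x)$ on all of $Y$, for a single $c$. Every
complete block $B$ now satisfies
\[
 [k-1]\sum_{x\le B}h(x)+bc=0.
\]
In a complete $(k+1)$-space, sum this over the blocks through $x$ and
subtract the sum over the blocks through $y$. We obtain
$q^{k-1}[k-1](h(x)-h(y))=0$. Hence $[k-1]h$ takes a single value $h_0$,
and $[k]h_0+bc=0$. The degrees of $f$ are multiples of $[k-1]$ with sum
$[2]|f|$. Therefore
\[
 \sum_\ell f(\ell)g(\ell)=\frac{[2]|f|}{[k-1]}\,h_0+|f|c
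 =\frac{|f|}{b}\bigl([k]h_0+bc\bigr)=0.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:lattice}
Let $\dim T\ge2k+6$. Suppose that $f$ is divisible and is an integer
combination of graphs $\cL(T')$ with $T'\le T$ and $\dim T'\ge k$. Then
$f\in\Lambda(\cL(T))$.
\end{corollary}
\begin{proof}
The sum of all blocks of $T'$ is $\cL(T')$ times a Gaussian coefficient,
which is prime to $p$. So a multiple of $f$ prime to $p$ lies in
$\Lambda(\cL(T))$. Lemma~\ref{lem:lattice} gives the same for $q^Cf$.
\end{proof}

\begin{lemma}\label{lem:absorb}
For each $t\ge k+2$ there is a constant $d$ with the following property.
Let $\dim T=t$, let $\dim J\ge d$, and let $Z$ be a graph belonging to
$\Lambda(\cL(T))$. Then there is a partial design $\cY$ in $T\oplus J$,
with no line in $T$, such that $Z\cup\cL(\cY)$ is decomposable.
\end{lemma}
We call $\cY$ an \emph{absorber} for $Z$.
\begin{proof}
By Lemma~\ref{lem:decode}, $Z$ is a sum of at most $q^c$ blocks with
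signs $\pm1$, where $c$ is a constant. We modify this sum, adjoining
new independent vectors as needed.

\emph{Splitting.} For a block $A$, adjoin a new $k$-space $W$ and
identify both spaces with $\mathbb F_{q^k}$. Lemma~\ref{lem:gab} gives
two decompositions of $\cL(A)[W]$. The first, $\cG$, contains $A$. The
second, $\cG'$, consists of the lifts by $x^{q^2}+\alpha x+\beta x^q$,
each of which meets $A$ in dimension at most two. To \emph{split} $\pm A$
is to replace it by $\pm(\sum\cG'-\sum(\cG\setminus\{A\}))$. Each line of
$A$ then lies in one new block, which has the old sign and meets $A$
exactly in that line. Every other line of $\cL(A)[W]$ lies in one
positive and one negative block.

Split every block. Then split once more each resulting block that
contains a line of $T$. Every line outside $T$ now lies in at most one
negative block. A block $A$ that contains a line $\ell$ of $T$ meets $T$
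exactly in $\ell$. Let $W_A$ be the space adjoined in the second
splitting that produced $A$. Every vector of $A\setminus\ell$ has a
nonzero $W_A$-component. Only the blocks from that splitting have such
components, and $A$ is the only one among them with a line in $T$.

\emph{Elimination.} For each line $\ell\le T$, match the negative blocks
$A'$ through $\ell$ with distinct positive blocks $A$ through $\ell$.
This is possible because $Z(\ell)\ge0$. For a matched pair, take an
isomorphism $\theta:A\to A'$ fixing $\ell$ pointwise. Let $W$ be spanned
by $(\theta-1)(A)$ and two new vectors. Then $W$ is a $k$-space skew to
$A$, and $A'$ is a lift of $A$. Take decompositions $\cG\ni A$ and
$\cG''\ni A'$ of $\cL(A)[W]$, and replace $A-A'$ by
\[
 \sum(\cG''\setminus\{A'\})-\sum(\cG\setminus\{A\}).
\]
The new negative blocks partition $\cL(A)[W]\setminus\cL(A)$. This set
consists of the lines of $A'$ other than $\ell$, together with lines in
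neither $A$ nor $A'$. The latter occur in no other block. Indeed, an
earlier block has zero components on the two new vectors and on one of
$W_A,W_{A'}$, so it meets $A+W$ inside $A$ or inside $A'$. A block from
another elimination has zero components on all three, so it meets $A+W$
inside $\ell$.

After all eliminations, the negative blocks form a partial design $\cY$
with no line in $T$. The positive blocks have sum $Z+\cL(\cY)$, so they
decompose $Z\cup\cL(\cY)$.

It remains to bound the dimension. We adjoined at most $q^{c'}$ basis
vectors, for a constant $c'$, and each block involves at most $4k+2$ of
them. If $\dim J>(8k+4)(c'+1)$, we can map them greedily to vectors of
$J$, any $8k+4$ of which are independent. The induced linear map is
injective on the sum of $T$ and any two blocks. It therefore preserves
all the required properties.
\end{proof}

\section{Auxiliary fields and approximate decompositions}\label{sec:approx}

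A random $\Fq$-subspace fails to be complementary to a given subspace
with probability of order $1/q$. We need a common complement for many
more than $q$ subspaces. As in \cite{Gia}, linearity over an auxiliary
field removes the obstacle.

\begin{lemma}\label{lem:aux}
Let $e_i:S\to N_i$ be at most $q^a$ surjective linear maps, where the
$N_i$ have equal dimension. Then $S^a$ has a subspace that each
$e_i^{\oplus a}$ maps bijectively onto $N_i^a$.
\end{lemma}
\begin{proof}
Identify $S^a$ with $S\otimes\mathbb F_{q^a}$. The kernels become at most
$q^a$ subspaces over $\mathbb F_{q^a}$ of equal codimension. A common
complement can be built one vector at a time.
\end{proof}

The next lemma attaches to each lift of a line a label that selects a
hyperplane through the line. For a line $L\le U$, let $L^\perp$ be its
annihilator in $U^*$.

\begin{lemma}\label{lem:label}
Let $\dim U=u\ge4$. There are a space $W$, of dimension depending only on
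$u$, and linear maps $H_L:\Hom(L,W)\to L^\perp$, for $L\in\cL(U)$, with
the following properties.
\begin{enumerate}
\item For $0\ne x\in L$, the restriction of $H_L$ to the maps vanishing
at $x$ is surjective.
\item For each $\xi\in U^*$, there is a family of maps $\ker\xi\to W$
that restricts bijectively onto $H_L^{-1}(\xi)$ for every line
$L\le\ker\xi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $e=\binom u2-2$. Identifying $\bigwedge^2U$ with a field, the norm
gives a form $\nu$ of degree $e+2$ on $\bigwedge^2U$ with no nontrivial
zero. Let $\Omega$ be the space of homogeneous polynomials of degree $e$
on $\bigwedge^2U$ with coefficients in $\bigwedge^3U^*$. Put
$W_0=\Hom(U,\Omega)$.

For $B\le U$ and $\varphi\in\Hom(B,W_0)$, define a linear map
$\omega_\varphi:\bigwedge^2B\to\Omega$ by
\[
 \omega_\varphi(x\wedge y)=\varphi(x)(y)-\varphi(y)(x).
\]
Every linear map $\omega:\bigwedge^2B\to\Omega$ has this form. We may
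even prescribe $\varphi$ on a line of $B$, subject to agreement with
$\omega$ on that line. To see this, extend a basis $x_1,x_2$ of the line
to a basis of $B$. For $j\ge3$ and $i<j$, set
$\varphi(x_j)(x_i)=\varphi(x_i)(x_j)-\omega(x_i\wedge x_j)$, and choose
the remaining values freely.

For $L=\langle x,y\rangle$, $\pi=x\wedge y$ and $\psi\in\Hom(L,W_0)$, put
\[
 h_L(\psi)=\nu(\pi)^{-1}\bigl(\omega_\psi(\pi)(\pi)\bigr)(x,y,\cdot)\in L^\perp.
\]
By homogeneity, this does not depend on the basis of $L$. If $\psi(x)=0$,
then $\omega_\psi(\pi)$ is still arbitrary, so $h_L$ satisfies (1). Fix
$\xi$, put $B=\ker\xi$, and let $N_L=\ker h_L$. We prove two claims.

\emph{Some $\varphi_\xi\in\Hom(B,W_0)$ has $h_L(\varphi_\xi|_L)=\xi$ for
all $L\le B$.} Write $\nu=\sum_ig_if_i\nu_i$, where $g_i,f_i$ are linear
forms and $\nu_i$ has degree $e$. Regard $f_i$ as an element of
$\bigwedge^2U^*$, and take
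$\omega(\pi)=\sum_ig_i(\pi)\,\nu_i\,(f_i\wedge\xi)$. The claim follows
because $(f_i\wedge\xi)(x,y,\cdot)=f_i(\pi)\xi$ for $x,y\in B$.

\emph{The space
$S=\{\varphi\in\Hom(B,W_0):\varphi|_L\in N_L\text{ for all }L\le B\}$
restricts onto each $N_L$.} Let $L_0=\langle x_0,y_0\rangle\le B$,
$\pi_0=x_0\wedge y_0$ and $\psi\in N_{L_0}$. Put
$\omega_0=\omega_\psi(\pi_0)$ and $\tau=\omega_0(\pi_0)$, so that
$\tau(x_0,y_0,\cdot)=0$. Then $\tau$ is a sum of terms
$\xi_1\wedge\xi_2\wedge\zeta$ with $\xi_1,\xi_2\in L_0^\perp$. Choose
$f\in\bigwedge^2U^*$ with $f(\pi_0)=1$, and let $\gamma(x\wedge y)$ be
the sum of the corresponding terms
\[
 (f\wedge\xi_1\wedge\xi_2)(x,y,\cdot,\cdot)\wedge\zeta .
\]
This defines a linear map $\gamma$ with $\gamma(\pi_0)=\tau$ and
$\gamma(x\wedge y)(x,y,\cdot)=0$. The polynomial $\omega_0-f^e\tau$
vanishes at $\pi_0$. It therefore equals $\sum_ig_i\theta_i$, where the
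$g_i$ are linear forms vanishing at $\pi_0$ and the $\theta_i$ have
degree $e-1$. Set
\[
 \omega(\pi)=f^e\,\gamma(\pi)+\sum_i\bigl(f(\pi)\,g_i-g_i(\pi)\,f\bigr)\theta_i.
\]
Then $\omega(\pi_0)=\omega_0$ and $\omega(\pi)(\pi)=f(\pi)^e\gamma(\pi)$.
An extension $\varphi$ of $\psi$ with $\omega_\varphi=\omega$ on
$\bigwedge^2B$ thus lies in $S$.

Now put $a=2u$ and $W=W_0^a$, and let $H_L$ apply $h_L$ to the first
coordinate. By Lemma~\ref{lem:aux}, some $\mathcal C_1\le S^a$ restricts
bijectively onto every $N_L^a$. By the same lemma, some
$\mathcal C_2\le\Hom(B,W_0)^{a-1}$ is mapped bijectively onto every
$(L^\perp)^{a-1}$ by restricting to $L$ and applying $h_L$. Hence
$\mathcal C_1+(0\oplus\mathcal C_2)$ restricts bijectively onto
$\ker H_L=N_L\oplus\Hom(L,W_0)^{a-1}$. Its translate by
$(\varphi_\xi,0,\ldots,0)$ satisfies (2).
\end{proof}

As $\xi$ varies, the lifts of $\ker\xi$ given by (2) cover each line of
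$\cL(U)[W]$ exactly once.

\begin{proposition}\label{prop:approx}
Let $Y$ be $\eta$-dense in $V$, where $v=\dim V>k$, and let $c$ be a
constant. There are a space $W$, of dimension depending only on $v$ and
$c$, and a partial design in $Y[W]$ whose leftover is
$(q^{2k}\eta+q^{-c})$-sparse outside $W$.
\end{proposition}
\begin{proof}
Start with the family $\{V\}$ and perform $j=2v+c$ successive blow-ups
by spaces of a sufficiently large constant dimension. At each stage,
replace every member of dimension $k$ by the lifts from
Lemma~\ref{lem:gab}. Replace every larger member by the lifts from
Lemma~\ref{lem:label}, using Lemma~\ref{lem:gab} for the surplus
coordinates. If $W$ is the sum of the added spaces, the final family
covers each line of $\cL(V)[W]$ exactly once. Keep the members that have
dimension $k$ and project to $Y$-complete blocks.

Fix a vector outside $W$, with projection $x$, and a line $L\in Y$
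through $x$. Choose a uniformly random lift of $L$ through the fixed
vector, one stage at a time. Suppose that the current member containing
the line has dimension greater than $k$. By Lemma~\ref{lem:label}(1),
the next label is uniform. The member is therefore replaced by a lift
of a uniformly random hyperplane through the line, unless the label is
zero, which has probability at most $q^{-2}$.

The probability of never reaching dimension $k$ is thus at most
$2^jq^{-2(j-v)}\le q^{-c}$. If dimension $k$ is reached, the projection
of the final block is uniform among the blocks through $L$.
Lemma~\ref{lem:ext}(2) completes the proof.
\end{proof}

\section{Orbits and an exact lifting theorem}\label{sec:lift}

Let $F=\mathbb F_Q$ be an auxiliary field, let $A=F^d$, and put $N=|A|$.
Let $\iota:V\to F$ be linear, and consider lines and blocks on which
$\iota$ is injective. The additive group of maps $\alpha\iota$, with
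$\alpha\in A$, acts by translation on the lifts of a line $\ell$ to
$V\oplus A$. By Lemma~\ref{lem:gab}, each $\psi:\ell\to A$ is uniquely
$\alpha\iota+\beta\iota^q$ with $\alpha,\beta\in A$. We write
$\beta=\beta_\ell(\psi)$. The orbits are therefore indexed by pairs
$(\ell,\beta)$, which we call \emph{classes}. Each point lying over a
point of $\ell$ is on exactly one line of each class.

For a block $B$ and $\varphi\in\Hom(B,A)$, the lifts of $B$ by the maps
$\varphi+\alpha\iota$ decompose the union of the classes
$(\ell,\beta_\ell(\varphi))$ with $\ell\le B$. We call this set of $b$
classes a \emph{tile} over $B$.

For $\ell=\langle x,y\rangle$, the functional $\beta_\ell$ on $\Hom(B,F)$
is a nonzero multiple of evaluation at
$\iota(y)\otimes x-\iota(x)\otimes y\in F\otimes\ell$. This vector does
not lie in $F\otimes P$ for any point $P$. Hence the functionals
belonging to two distinct lines are $F$-independent. This has two
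consequences.

First, the values of a uniformly random tile at two distinct lines are
independent and uniform. Second, if $Q\ge q^{4k}$, some
$\varphi_0\in\Hom(B,F)$ has pairwise distinct values
$\sigma(\ell)=\beta_\ell(\varphi_0)$. Since $\beta_\ell(\iota^q)=1$,
every function
\begin{equation}\label{eq:tiles}
 \ell\longmapsto a+\sigma(\ell)\,a'\qquad(a,a'\in A)
\end{equation}
is then a tile.

The next lemma shows that equal numbers of classes can be removed over
the lines of a block, wherever those classes lie. Its mechanism is the
switch between the two rulings of the quadric $\theta z=x(x-1)$.

\begin{lemma}\label{lem:switch}
Let $Q\ge q^{4k}$ and $N\ge4b^2Q^4$. For each line $\ell$ of a block $B$,
let $R_\ell\subseteq A$ have the same size $\lambda\le N/(4b^3Q^4)$.
Then, in the blow-up by $A\oplus F$, the set of classes $(\ell,z)$ with
$z\in(A\setminus R_\ell)\times F$ is a disjoint union of tiles.
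\end{lemma}
\begin{proof}
Name the lines by the values $t=\sigma(\ell)$, which form a set
$S\subseteq F$ of size $b$. By \eqref{eq:tiles}, every affine function
$S\to A\oplus F$ is a tile. Put $Z=\bigcup_tR_t$, and start with the
constant tiles having values in $(A\setminus Z)\times F$. At position
$t$, the set $(Z\setminus R_t)\times F$ remains to be covered. The sets
$Z\setminus R_t$ have equal size, at most $b\lambda$. Split them into
transversals $(u_t)_{t\in S}$, which we treat in turn.

Given a transversal, choose independent uniform $a,a',w_t\in A$. Put
$a_t=a+ta'$ and $\delta_t=u_t-a_t$, and consider the vectors
\[
 a_t+x\delta_t+\theta w_t\qquad
 \bigl(t\in S,\ (x,\theta)\in\{(0,0)\}\cup(F\times F^*)\bigr).
\]
There are at most $bQ^2$ of them. Each of them, and each difference of
two of them, is uniformly distributed. We want them to be distinct, to
avoid $Z$, and to avoid the vectors used for earlier transversals. At
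most $2b^2\lambda Q^2$ vectors are forbidden, so the probability of
failure is at most $(2b^3\lambda Q^4+b^2Q^4)/N<1$. Fix a successful
choice.

For $t\in S$ and $c,\theta\in F$, put
\begin{align*}
 \Gamma_{t,c}(\theta)&=\bigl(a_t+\theta(c\delta_t+w_t),\ -c+\theta c^2\bigr),\\
 \Gamma'_{t,c}(\theta)&=\bigl(u_t+\theta(c\delta_t+w_t),\ c+\theta c^2\bigr).
\end{align*}
The vectors $\Gamma_{t,c}(\theta)$ are all distinct, and their constant
tiles are still present. For each $t$ and $c$, replace these $Q$ constant
tiles by the $Q$ tiles $\sigma\mapsto\Gamma_{t,c}(\sigma-t+\mu)$, with
$\mu\in F$. The covered set does not change.

Next, for each $t$ and $c$, replace the tile
$\sigma\mapsto\Gamma_{t,c}(\sigma-t)$ by
$\sigma\mapsto\Gamma'_{t,c}(\sigma-t)$. Fix $t$ and a position with
$\theta=\sigma-t\ne0$. As $c$ varies, both families cover the set
\[
 \bigl\{\bigl(a_t+x\delta_t+\theta w_t,\ x(x-1)/\theta\bigr):x\in F\bigr\}
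\]
exactly once: take $x=\theta c$ and $x=1+\theta c$, respectively. At
position $t$, the first family covers $\{a_t\}\times F$ and the second
covers $\{u_t\}\times F$.

Finally, add the tiles $\sigma\mapsto(a+\sigma a',c)$, for $c\in F$.
They cover the released classes. The net effect is to cover
$\{u_t\}\times F$ at each position $t$, as required.
\end{proof}

\begin{proposition}\label{prop:repair}
There is a constant $c_1$, depending only on $k$, such that the following
holds with $\eta=q^{-c_1}$. Let $K<V$ have codimension $s$, and let $Y$
be $\eta$-dense outside $K$. Let $\cT$ be a partial design in $Y$ whose
leftover is $\eta q^{-4s}$-sparse outside $K$. For every constant $c$
there is a space $W$, of dimension bounded in terms of $c$ and $\dim V$,
such that:
\begin{enumerate}
\item there is a partial design in $Y[W]$ whose leftover is
$q^{-c}$-sparse outside $K\oplus W$;
\item if $Y$ is divisible, then $Y[W]$ is decomposable.
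\end{enumerate}
\end{proposition}
\begin{proof}
We take $c_1\ge4k$ large in terms of $k$. Density gives $s>c_1$. Identify
$V/K$ with $F=\mathbb F_Q$, where $Q=q^s$, and let $\iota$ be the
quotient map. Put $A=F^d$, where the constant $d$ is large in terms of
$c$ and $\dim V$, and put $W=A\oplus F$. Write
\[
 Y^*=\cL(\cT),\qquad\rho=\eta Q^{-4},\qquad
 \lambda=\lfloor\eta^{1/2}Q^{-4}N\rfloor.
\]
The graph $Y^*$ is $2\eta$-dense outside $K$.

If $Y$ is divisible, put $N'=N$. Otherwise let $N'$ be the largest
multiple of $D$ not exceeding $N$. In both cases $N'Y\in\Lambda(Y)$, by
Lemmas~\ref{lem:decode} and~\ref{lem:lattice}. Discard $N-N'$ classes
over each line of $Y$. Their union is $D/N$-sparse, and it is empty in
the divisible case. It suffices to decompose the blow-up by $F$ of the
remaining classes.

\emph{Weights.} We seek nonnegative integer weights on the $Y$-complete
blocks, with total weight $N'$ on each leftover line and total weight
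$\lambda$ on each line of $Y^*$. The target function is
$N'Y-(N'-\lambda)Y^*$, which lies in $\Lambda(Y)$.

Let $\Delta$ be the number of $k$-subspaces of $V$ through a line. By
Lemma~\ref{lem:decode}, there is a constant power $M$ of $q$, independent
of $d$, such that every element of $\Lambda(Y)$ with values in
$[0,\Delta]$ has a representation with coefficients bounded by $M$. We
first construct real weights, all at least $M$.

Give weight $M$ to each block containing at least two leftover lines.
For each leftover line, spread its remaining demand evenly over the
blocks in which it is the only leftover line. By Lemma~\ref{lem:ext},
there are at least $\Delta/2$ such blocks, so their weights lie between
$N/(2\Delta)$ and $2N/\Delta$. By the same lemma, the weight placed so
far on a line of $Y^*$ is at most $M\Delta+2q^{2k}\rho N$.

Now give weight $\lambda/\Delta$ to each $Y^*$-complete block. Let
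$\varepsilon(\ell)$ be $\lambda$ minus the total weight on $\ell\in Y^*$.
For large $d$,
\[
 |\varepsilon(\ell)|\le2q^{2k}\eta\lambda+M\Delta+2q^{2k}\rho N
 \le8q^{2k}\eta^{1/2}\lambda .
\]
For each $\ell\in Y^*$, average the identity \eqref{eq:decode} over all
$Y^*$-complete $(k+2)$-spaces through $\ell$, and add
$\varepsilon(\ell)/D$ times the result to the weights. All the totals
are now correct.

To bound this correction, let $\Delta'$ and $\Delta''$ be the numbers of
$(k+2)$-spaces through a line and through a block. Double counting gives
$\Delta\Delta''=b\Delta'$. Each average has at least $\Delta'/2$ terms.
The weight of a block therefore changes by at most
\[
 \Delta''q^{2k+2}\cdot\frac{2q^C}{\Delta'}\max|\varepsilon|
 \le16\,b\,q^{4k+2+C}\eta^{1/2}\,\frac\lambda\Delta\le\frac\lambda{2\Delta},
\]
provided that $c_1$ is large. Thus all weights are at least $M$ for
large $d$.

Round the weights down. The resulting deficit lies in $\Lambda(Y)$ and
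has values in $[0,\Delta]$, so it can be corrected by changing each
weight by at most $M$. We obtain the required nonnegative integer
weights. Blocks with at least two leftover lines have weight at most
$2M$.

\emph{Placement.} Over each block we choose as many tiles as its weight,
all disjoint and avoiding the discarded classes. Begin with the blocks
having at least two leftover lines. At this stage at most $D+2M\Delta$
classes are unavailable over any line, so a random tile succeeds with
positive probability.

For each leftover line $\ell$, the number of its free classes now equals
the total weight of the remaining blocks through $\ell$. Assign the
classes to these blocks accordingly. For each such class, choose a
random tile through it over the assigned block. Its other $b-1$ values
are uniform and lie over lines of $Y^*$. Over such a line at most
$\lambda+D<N/b$ classes are ever unavailable, so a valid choice exists.
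Place the tiles over $Y^*$-complete blocks in the same way.

\emph{Completion.} Every class over a leftover line is now covered or
discarded. Over each line of $Y^*$, exactly $\lambda+N-N'$ classes are
covered or discarded. This number is at most $N/(4b^3Q^4)$ when $c_1$
and $d$ are large. Apply Lemma~\ref{lem:switch} to each block of $\cT$,
and decompose the blow-up by $F$ of the placed tiles using
Lemma~\ref{lem:gab}.
\end{proof}

The sparsity required in Proposition~\ref{prop:repair} depends on the
degree of the auxiliary field. We remove this dependence by first using
several auxiliary fields of small degree.

\begin{theorem}\label{thm:lift}
There is a constant $c_0$, depending only on $k$, and for each $v$ a
constant $w(v)$, with the following property. If $Y$ is a divisible
$q^{-c_0}$-dense graph in a space $V$ of dimension at most $v$, then
$Y[W]$ is decomposable whenever $\dim W\ge w(v)$.
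\end{theorem}
\begin{proof}
Put $s=c_1+k+2$, $c_0=c_1+4s+2k+2$ and $\eta=q^{-c_1}$. We may assume
that $\dim V=v$, and density gives $v>c_0$. Put $\tau=\eta q^{-5v-2}$. By
Proposition~\ref{prop:approx}, some blow-up $Y[K]$ of bounded dimension
contains a partial design $\cT$ whose leftover is
$\frac12\eta q^{-4s}$-sparse outside $K$.

Fix a basis of $V$. We perform one round for each projection $\pi$ of
$V$ onto $s$ of the coordinates. In each round, $K$ and $\cT$ denote the
current space and partial design. Put $K'=\ker\pi\oplus K$. Let $\cT'$
consist of the blocks of $\cT$ skew to $K'$. Let $Y'$ consist of
$\cL(\cT')$ and the leftover lines skew to $K'$.

We claim that $Y'$ is $\eta$-dense outside $K'$. Fix $x\notin K'$. A
space $\langle x,y\rangle$ outside $Y'$ is outside $Y[K]$, or meets $K'$,
or lies in a block of $\cT$ that meets $K'$. Each such block contains a
line through $x$ that meets $K'$. There are at most $|K'|$ of these
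lines, and each lies in at most one block of $\cT$. The probability is
therefore at most $q^{-c_0}+q^{1-s}+q^{k-s}\le\eta$, as claimed.

Apply Proposition~\ref{prop:repair}(1) to $Y'$ and $\cT'$, with
$q^{-c}=\tau$. Blow up the other blocks of $\cT$ by the same space, using
Lemma~\ref{lem:gab}. The new leftover consists of a $\tau$-sparse graph
and the blow-up of the old leftover lines that meet $K'$. There are at
most $2^v$ rounds, so the leftover stays $\eta q^{-4s}$-sparse, and the
proposition applies in every round.

Every line of $V$ is mapped injectively by one of the projections $\pi$.
Hence nothing of the original leftover survives all the rounds. The
final leftover is $2^v\tau$-sparse outside $K$, and
$2^v\tau\le\eta q^{-4v}$. The graph $Y[K]$ is divisible and $\eta$-dense
outside $K$, which has codimension $v$. Proposition~\ref{prop:repair}(2)
decomposes a further blow-up.

All the dimensions used are bounded in terms of $v$. By
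Lemma~\ref{lem:gab}, every blow-up with at least $k$ more dimensions is
decomposable as well.
\end{proof}

\section{Holes and all sufficiently large admissible dimensions}\label{sec:holes}

A blow-up by $W$ contains no line that meets $W$. To cover these lines,
we study the graphs
\[
 \cH(U,W)=\cL(U\oplus W)\setminus\cL(W).
\]
By Lemma~\ref{lem:adm}, this graph is divisible when $k(k-1)$ divides
$\dim U$ and $\dim W$ is admissible.

Fix a multiple $u$ of $k(k-1)$ with $u\ge c_0$. Then fix a multiple $e$
of $k(k-1)$ with $e\ge\max\{u,w(2u)\}$. In the next two lemmas, $U$ and
$E$ have dimensions $u$ and $e$. When $W$ is a field and $\iota:U\to W$
is injective, let $U_\alpha$ be the lift of $U$ by $\alpha\iota$. The
spaces $U_\alpha$, for $\alpha\in W$, partition the points of
$U\oplus W$ outside $W$.

\begin{lemma}\label{lem:uniform}
The graph $\cH(U,W)[E]$ is decomposable whenever $\dim W$ is admissible.
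\end{lemma}
\begin{proof}
We use induction on $\dim W$. If $\dim W\le u$, then $\cH(U,W)$ is
divisible and $q^{-u}$-dense, and Theorem~\ref{thm:lift} applies.

Otherwise write $W=F\oplus W'$, where $F$ is a field of degree $u$. Put
$Y=\cH(U,F)\setminus\bigcup_{\alpha\in F}\cL(U_\alpha)$, which is
$q^{-u}$-dense in $U\oplus F$. Separating the lines according to whether
they meet $W'$ gives
\[
 \cH(U,W)=Y[W']\ \sqcup\ \bigsqcup_{\alpha\in F}\cH(U_\alpha,W').
\]
Since $\dim W'$ is admissible, this identity shows that $Y$ is divisible.
Now $Y[W'\oplus E]$ is decomposable by Theorem~\ref{thm:lift}, and each
$\cH(U_\alpha,W')[E]$ is decomposable by induction.
\end{proof}

Let $\Sigma(U,E)$ be the set of lines of $U\oplus E$ that meet $E$ in
exactly one point. Its degrees are $[e]$ and $q^{e-1}[u]$, and its size
is $q^{e-1}[e][u]$, so it is divisible. It equals
$\cL(U\oplus E)-\cL(E)-\cL(U)[E]$, and Lemma~\ref{lem:gab} partitions the
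last term into graphs of $u$-spaces. By Corollary~\ref{cor:lattice} and
Lemma~\ref{lem:absorb}, the graph $\Sigma(U,E)$ has an absorber $\cY$ in
$U\oplus E\oplus J$, where $d=\dim J$ is a constant. Fix this absorber.

\begin{lemma}\label{lem:transfer}
If $\dim W$ is admissible and at least $2(u+e+d)$, then the graph
$\cH(U,E\oplus W)\cup\cL(\cY)[W]$ is decomposable.
\end{lemma}
\begin{proof}
Regard $W$ as a field, and choose $\iota:U\oplus E\oplus J\to W$ with
kernel $E$. Separating the lines according to whether they meet $E$
gives
\[
 \cH(U,E\oplus W)=\cH(U,W)[E]\ \sqcup\
 \bigsqcup_{\alpha\in W}\Sigma(U_\alpha,E).
\]
The first part is decomposable by Lemma~\ref{lem:uniform}.

No line $\langle x,y\rangle$ of $\cY$ lies in $E$. Hence
$\iota(x)\iota'(y)-\iota(y)\iota'(x)$ is a nonzero $W$-linear functional
of $\iota'\in\Hom(U\oplus E\oplus J,W)$. There are fewer than $|W|$
lines, so some $\iota'$ makes all these expressions nonzero. The lifts
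$\cY_{\alpha,\beta}$ of $\cY$ by the maps $\alpha\iota+\beta\iota'$ then
partition $\cL(\cY)[W]$.

The map $x\mapsto x+\alpha\iota(x)$ fixes $E$ and sends $U$ to
$U_\alpha$. So $\cY_{\alpha,0}$ is an absorber for $\Sigma(U_\alpha,E)$.
Use these absorbers, and keep the blocks of $\cY_{\alpha,\beta}$ for
$\beta\ne0$.
\end{proof}

\begin{proposition}\label{prop:hole}
There are constants $m$ and $\kappa$, with $k(k-1)\mid m$, such that
$\cH(V_0,K)$ is decomposable whenever $m\mid\dim V_0$ and $\dim K$ is
admissible and at least $\kappa$.
\end{proposition}
\begin{proof}
Let $m$ be a multiple of $u$ with $m\ge u+d+c_0+1$. By iterating along a
chain of subspaces, we may assume that $\dim V_0=m$. Write
\[
 K=K_1\oplus W,\qquad K_1=K'\oplus K'',\qquad
 \dim K'=e(m+1),\quad\dim K''=2m.
\]
Then $\dim W$ is admissible, and it is large when $\kappa$ is large.

Regard $K''$ as a field, and fix an injection $\iota:V_0\to K''$. Take a
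spread $\mathcal S$ of $u$-spaces in $V_0$. For the members
$X\in\mathcal S$, choose pairwise skew $e$-spaces $E_X\le K'$ and
distinct elements $\beta_X\in K''$. For each $X$, also choose a $d$-space
$J_X\le V_0$ skew to $X$ and a complement $K_X$ of $E_X$ in $K'$. Regard
$K_X$ as a field, and fix an injection $\iota_X:V_0\to K_X$.

Identify $U,E,J$ with $X,E_X,J_X$. For $\alpha\in K_X$ and
$\alpha'\in K''$, let $j:U\oplus E\oplus J\to V_0\oplus K_1$ be the
embedding that is the identity on $E_X$ and satisfies
\[
 j(x)=x+\alpha\iota_X(x)+\alpha'\iota(x)+\beta_X\iota(x)^q
 \qquad(x\in X\oplus J_X).
\]
As $X,\alpha,\alpha'$ vary, the sets $j(U\oplus E)\setminus j(E)$
partition the vectors outside $K_1$.

Put $Z=\cH(U,E)\cup\cL(\cY)$. The graphs $j(Z)$ have no line in $K_1$,
and they are pairwise disjoint. Indeed, a line of $j(Z)$ either meets
$K_1$ in a point of $E_X$, or is skew to $K_1$ and has class $\beta_X$ in
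its $K''$-component. In both cases it determines $X$. Any of its vectors
outside $K_1$ then determines $\alpha$ and $\alpha'$.

Let $Y=\cH(V_0,K_1)\setminus\bigcup_jj(Z)$. For $0\ne x\in K_1$, the
condition $\langle x,y\rangle\notin Y$ forces the $V_0$-component of $y$
into a fixed space of dimension at most $u+d$. For $x\notin K_1$, it
forces $y\in\langle x\rangle+K_1$, or forces the class of the
$K''$-component to be one of the at most $q^m$ elements $\beta_X$. These
events have probabilities at most $q^{u+d-m}$ and $q^{1-m}+q^{-m}$,
respectively. Hence $Y$ is $q^{-c_0}$-dense.

Extend each $j$ by the identity on $W$. Separating the lines according
to whether they meet $W$ gives
\[
 \cH(V_0,K)=Y[W]\ \sqcup\ \bigsqcup_j
 j\bigl(\cH(U,E\oplus W)\cup\cL(\cY)[W]\bigr).
\]
Each term indexed by $j$ is decomposable by Lemma~\ref{lem:transfer}. It
follows that $Y$ is divisible. Since $V_0\oplus K_1$ has constant
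dimension, Theorem~\ref{thm:lift} decomposes $Y[W]$ when $\kappa$ is
large.
\end{proof}

It remains to fill one hole of bounded dimension. We place it where
Theorem~\ref{thm:lift} can accommodate its absorber.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:embed}]
Admissibility is necessary by Lemma~\ref{lem:adm}. It therefore suffices
to prove Theorem~\ref{thm:embed}.

Enlarge $\kappa$ so that $\kappa\ge\max\{t_0,2k+6\}$. Given an admissible
$n$, choose $t\equiv n\pmod m$ with $\kappa\le t<\kappa+m$. Then $t$ is
admissible. Let $T$ be a $t$-space containing $\Fq^{t_0}$. By
Corollary~\ref{cor:lattice} and Lemma~\ref{lem:absorb}, the graph
$\cL(T)\setminus\cL(\mathcal A)$ has an absorber $\cY_T$ in
$T\oplus J_T$. Here $r=\dim J_T$ is a constant, which we take larger than
$c_0$ and the same for all the possible values of $t$.

Let $F$ be a field whose degree is a constant multiple of $m$ and at
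least $\kappa+m$. Put $V=F\times F^r$, and let $\mathcal D$ be the spread
of one-dimensional $F$-subspaces of $V$. Place $T$ inside
$X_0=F\times0$, and take $J_T=0\times\Fq^r$. For a vector of
$T\oplus J_T$ outside $T$, the only $F$-multiples that remain in
$T\oplus J_T$ are its $\Fq$-multiples. Hence no line of $\cY_T$ lies in a
member of $\mathcal D$. Put
\[
 Y=\cL(V)\setminus\Bigl(\cL(\cY_T)\cup\bigcup_{X\in\mathcal D}\cL(X)\Bigr).
\]
The members of $\mathcal D$ and the space $T\oplus J_T$ have codimension
at least $r>c_0$ in $V$. So $Y$ is $q^{-c_0}$-dense.

Let $W$ have dimension $n-\dim V$, which is admissible and large when
$n$ is large. The graph $\cL(V\oplus W)$ is the disjoint union of
\[
 \cH(X,W)\ \ (X\in\mathcal D\setminus\{X_0\}),\qquad
 \cL(X_0\oplus W)\setminus\cL(T),\qquad
 \cL(T)\cup\cL(\cY_T)[W],\qquad Y[W].
\]
The graphs of the first two kinds are decomposable by
Proposition~\ref{prop:hole}; for the second, note that $m$ divides
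$\dim(X_0\oplus W)-t$. By Lemma~\ref{lem:gab}, the graph $\cL(\cY_T)[W]$
has a decomposition containing $\cY_T$. Replace $\cY_T$ by $\mathcal A$
together with a decomposition of
$(\cL(T)\setminus\cL(\mathcal A))\cup\cL(\cY_T)$. This decomposes the
third graph.

Since $n$ is admissible, the remaining graph $Y[W]$ is divisible, and
hence so is $Y$. Theorem~\ref{thm:lift} decomposes $Y[W]$ for all $n$
beyond a threshold that depends only on $k$ and $t_0$. The resulting
$S_q(2,k,n)$ contains $\mathcal A$.
\end{proof}

\section{Further questions}

The theorem of Keevash, Sah and Sawhney holds for every strength $t$,
and it is natural to ask for a threshold independent of $q$ in that
generality. Our proof uses $t=2$ in the gluing argument of
Lemma~\ref{lem:lattice}, in the description of the orbits by a single
coefficient, and throughout Section~\ref{sec:holes}. For larger $t$, a
subspace can meet the hole in several different dimensions, and each
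case would need its own treatment.

The size of $n_0(k)$ is governed by the repeated blow-ups in
Proposition~\ref{prop:approx} and Theorem~\ref{thm:lift}. We do not know
whether it can be taken polynomial in $k$. Even for $k=3$, the least
dimension in which a system exists over every finite field remains
unknown.

\end{document}
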